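\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\underline\delta}
\newcommand{\od}{\overline\delta}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}

\title[$C^1$ entropy formula and domination]{The Ledrappier--Young formula for $C^1$ diffeomorphisms: undominated blocks and the necessity of domination}
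\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Ledrappier--Young formula for an arbitrary block of positive Lyapunov exponents of a $C^1$ diffeomorphism, assuming domination only at the two ends of the block. The transverse dimensions in the formula may depend on the scale, and this cannot be avoided. We construct an ergodic measure on a $C^1$ uniformly hyperbolic set whose lower and upper unstable dimensions are the two extreme values that the formula permits. In particular, the Eckmann--Ruelle conjecture is false in class $C^1$.

With no domination the formula fails altogether. We construct an area-preserving $C^1$ diffeomorphism of the disc with zero metric entropy and nonzero exponents on an ergodic set of almost full area. Hence Pesin's entropy formula is also false in class $C^1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

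\subsection{Introduction}
Ruelle's inequality \cite{Ru} bounds the entropy of an invariant measure by the sum of its positive Lyapunov exponents. For $C^{1+\alpha}$ diffeomorphisms the gap in this inequality is well understood. It vanishes for smooth measures, by Pesin's formula \cite{Pe}. In general it is accounted for by dimension, as shown by Young \cite{Y1} on surfaces and by Ledrappier and Young \cite{LY1,LY2} in all dimensions; see Brown \cite{Br} for the passage from $C^2$ to $C^{1+\alpha}$. Barreira, Pesin and Schmeling \cite{BPS} then proved the Eckmann--Ruelle conjecture, which says that ergodic hyperbolic measures are exact dimensional.

In class $C^1$, Pesin's invariant manifolds need not exist \cite{Pu,BCS}. They do exist under a dominated splitting \cite{ABC}, and Pesin's formula holds under domination and for generic volume-preserving diffeomorphisms \cite{Ta,ST}. Following his work with Gan and Yang \cite{GTY}, Tong \cite{T2} proved the transverse Ledrappier--Young formula for a simple exponent that is separated by domination from both of its neighbours. In \cite{T3} he removed the restriction on the multiplicity and obtained the full formula when every positive exponent is separated in this way. Whether the conditional measures are exact dimensional under less domination was left open in \cite[Section 1.2]{T2}.

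In this paper we determine what happens to exponents that are not separated from each other. Let $f$ be a $C^1$ diffeomorphism of a closed Riemannian manifold $M$, and let $m$ be an ergodic probability measure. Let $\lambda_1>\lambda_2>\cdots$ be its exponents, of which the first $u$ are positive. Let $E^j$ be the Oseledets bundles and $d_j=\dim E^j$. Write $E^{(i)}=E^1\oplus\dots\oplus E^i$, and let $E^{\widehat{(i)}}$ be the sum of the other bundles.

\begin{maintheorem}[Theorem \ref{t:block}]
Let $0\le p<q\le u$, and suppose that the splitting into the three bundles $E^{(p)}$, $E^{p+1}\oplus\dots\oplus E^q$, $E^{\widehat{(q)}}$ is dominated on $\supp m$. For $m$-a.e.\ $x$ and every accumulation point $\delta$ of
\[
\frac{\log m^q_x(B^q(x,\rho))-\log m^p_x(B^p(x,\rho))}{\log\rho},\qquad \rho\to0,
\]
there are numbers $\gamma_j\in[0,d_j]$ such that
\[
\delta=\sum_{p<j\le q}\gamma_j,\qquad h_q-h_p=\sum_{p<j\le q}\lambda_j\gamma_j .
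\]
\end{maintheorem}

Here $m^i_x$, $B^i$ and $h_i$ are the conditional measures, balls and entropy along the $i$-th unstable manifolds. The case $q=p+1$ contains the transverse formulas of \cite{T2,T3}.

One would like to go further and obtain the classical formula, with exact dimensions, for every $C^1$ diffeomorphism. We show that this is impossible. The quotient above can oscillate over the whole permitted interval, even on a uniformly hyperbolic set (Theorem \ref{t:er}). With no domination at all, even Pesin's formula fails (Theorem \ref{t:pesin}).

\subsection{Entropy formulas}
Put $\Lambda=\supp m$ and $\lambda^+=\max(\lambda,0)$. An invariant splitting $E\oplus F$ over $\Lambda$ is \emph{dominated} if $\|Df^N|_F\|\,\|(Df^N|_E)^{-1}\|\le\frac12$ on $\Lambda$ for some $N$. Such a splitting is continuous. We call $i\in\{0,\dots,u\}$ a \emph{dominated index} if $E^{(i)}\oplus E^{\widehat{(i)}}$ extends to a dominated splitting over $\Lambda$. The index $0$ is always dominated. For it we put $W^0(x)=\{x\}$, $h_0=0$ and $\lambda_0=\infty$.

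We use the following facts from \cite[Section 8]{ABC}; see also \cite[Section 2]{T3}. Let $i\ge1$ be dominated and $\lambda_{i+1}^+<a<\lambda_i$. For a.e.\ $x$, the set
\[
W^i(x)=\{y: e^{an}d(f^{-n}x,f^{-n}y)\to0\}
\]
does not depend on $a$ and is an injectively immersed $C^1$ manifold tangent at $x$ to $E^{(i)}(x)$. On a neighbourhood of $x$ in this manifold,
\begin{equation}\label{e:loc}
d(f^{-n}x,f^{-n}y)\le C(x)e^{-an}d(x,y)\qquad(n\ge0).
\end{equation}

A measurable partition $\xi$ is \emph{subordinate} to $W^i$ if $f\xi\prec\xi$, if $\bigvee_{n\ge0}f^{-n}\xi$ is the partition into points, and if a.e.\ atom $\xi(x)$ lies in $W^i(x)$ and contains a neighbourhood of $x$ there. The partial entropy $h_i=H(f^{-1}\xi\mid\xi)$ does not depend on $\xi$ (\cite[Lemma 3.1.2]{LY1}, \cite[Section 3]{T2}). Let $m^i_x$ be the conditional measures on $\xi$, let $B^i$ denote intrinsic balls in $W^i$, and put
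\[
\ell_i(x,t)=-\log m^i_x\big(B^i(x,e^{-t})\big),\qquad \ell(x,t)=-\log m\big(B(x,e^{-t})\big).
\]
Conditional measures on two partitions whose atoms are leaf neighbourhoods are locally proportional. So a change of $\xi$ changes $\ell_i$ by $O(1)$ as $t\to\infty$. The lower and upper limits of $\ell_i/t$ are the dimensions $\ud_i$ and $\od_i$.

Given $p<q$, let $D^-(h)$ and $D^+(h)$ be the minimum and the maximum of $\sum_{p<j\le q}\gamma_j$ subject to $0\le\gamma_j\le d_j$ and $\sum_{p<j\le q}\lambda_j\gamma_j=h$. The minimum is reached by filling the largest exponents first. The maximum, which is of Kaplan--Yorke type, is reached by filling the smallest first. In particular $h/\lambda_{p+1}\le D^-(h)\le D^+(h)\le h/\lambda_q$.

\begin{theorem}[Block entropy formula]\label{t:block}
Let $p<q$ be dominated indices. Then $0\le h_q-h_p\le\sum_{p<j\le q}\lambda_jd_j$, and for $m$-a.e.\ $x$,
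\[
D^-(h_q-h_p)\le\liminf_{t\to\infty}\frac{\ell_q-\ell_p}{t}\le\limsup_{t\to\infty}\frac{\ell_q-\ell_p}{t}\le D^+(h_q-h_p).
\]
\end{theorem}

This is a restatement of the Main Theorem. It implies that $\ud_q-\ud_p$ and $\od_q-\od_p$ lie in the same interval. For $q=p+1$ the interval is the point $(h_q-h_p)/\lambda_q$. We then recover \cite[Theorem 1.1]{T3}, in the stronger form that the quotient itself converges. For longer blocks the $\gamma_j$ need not be unique.

\subsection{Measure dimension}
Let $E^u,E^c,E^s$ be the bundles of the positive, zero and negative exponents. Let $\ell_s$ be the function $\ell_u$ of $f^{-1}$.

\begin{theorem}[Product structure]\label{t:prod}
If $E^u\oplus E^c\oplus E^s$ is dominated on $\Lambda$, then for $m$-a.e.\ $x$,
\[
-o(t)\le\ell(x,t)-\ell_u(x,t)-\ell_s(x,t)\le t\dim E^c+o(t).
\]
\end{theorem}

For hyperbolic measures, this removes the exactness hypothesis from \cite[Theorem 7.1]{T2}. The next statement was obtained in \cite[Section 1.3]{T2} for measures with dominated Oseledets splitting and simple intermediate exponents.

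\begin{corollary}\label{c:full}
Let $m$ be hyperbolic, with $E^u\oplus E^s$ dominated on $\Lambda$. Then $m$ has upper pointwise dimension $\dim M$ if and only if Pesin's formula holds for both $(f,m)$ and $(f^{-1},m)$.
\end{corollary}

\subsection{Necessity of domination}
The first example shows that Theorem \ref{t:block} is sharp.

\begin{theorem}\label{t:er}
\textup{(a)} Every closed $4$-manifold has a $C^1$ diffeomorphism with an ergodic measure $m$ as follows. The support of $m$ is uniformly hyperbolic, the entropy $h$ is positive, the exponents are $\lambda_1>\lambda_2>\lambda_3>0>\lambda_4$, the indices $2$ and $3$ are dominated, $h_2=h_3=h$, and
\[
\ud_2=\ud_3=h/\lambda_1<h/\lambda_2=\od_2=\od_3 .
\]
The measure $m$ is not exact dimensional.

\textup{(b)} Let $q\ge2$, multiplicities $d_1,\dots,d_q$, numbers $\lambda_1^*>\dots>\lambda_q^*>0$, $0<h^*<\sum\lambda^*_jd_j$ and $\eps>0$ be given. There is an ergodic measure on a $C^1$ uniformly hyperbolic set whose first $q$ exponents have these multiplicities, for which $q$ is dominated, a multiple of $(\lambda_1,\dots,\lambda_q,h_q)$ is $\eps$-close to $(\lambda_1^*,\dots,\lambda_q^*,h^*)$, and, with $p=0$,
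\[
\ud_q<D^-(h_q)+\eps,\qquad \od_q>D^+(h_q)-\eps .
\]
\end{theorem}

The measure in (a) satisfies the hypotheses of the main theorem of \cite{T2} with $i=3$. So the exactness question left open there has a negative answer.

\begin{theorem}\label{t:pesin}
For every $\eps>0$ there is an area-preserving $C^1$ diffeomorphism $f$ of the unit disc, equal to the identity near the boundary, with the following properties.
\begin{enumerate}
\item The entropy of $f$ with respect to area is zero.
\item There is a compact invariant set $K$ of area at least $(1-\eps)\pi$ such that the normalized area $m$ on $K$ is ergodic and has exponents $\lambda_1=-\lambda_2\ge1$.
\end{enumerate}
\end{theorem}

This map can be placed in any surface. Since $m$ has dimension $2$, there are no $\gamma_1,\gamma_2\in[0,1]$ with $\gamma_1+\gamma_2=\dim m$ and $h_m(f)=\lambda_1\gamma_1$. Thus the formulas of Pesin, Young and Ledrappier--Young all fail. To our knowledge, no $C^1$ counterexample to Pesin's formula for a smooth measure was known.

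\medskip
\noindent\textbf{Strategy of proof.}
The proofs in \cite{T2,T3} use holonomies with H\"older exponent close to $1$, which they obtain from the fact that the middle bundle has a single exponent. We use no holonomies. We follow a thin tube around a leaf of $W^p$, cut it whenever it becomes too thick, and count the orbit cylinders that meet it. The count weights cylinders by products of conditional probabilities, a device also used in \cite{T3} for cells of a transversal. The passage from tubes to balls follows the counting in \cite{BPS}. Tubes around strong leaves were studied by Ben Ovadia \cite{BO} in higher regularity. The opposite inequality combines \cite[Section 10]{LY2} with Ruelle's covering argument.

For Theorem \ref{t:er} we move the digits of a self-affine set between fast and slow directions, by slow rotations at smaller and smaller scales. Theorem \ref{t:pesin} is a construction of Anosov--Katok type \cite{AK}. It uses rotations in small discs as in Bochi \cite{Bo}, but to create growth. That a small rotation can destroy a cancellation in a product of matrices is familiar from \cite{Y2}. Odometers with nonzero exponents, in dimension three, appear in \cite{BCS}.

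\medskip
\noindent\textbf{Organization.}
Sections \ref{s:geo} and \ref{s:part} contain the geometric and measure-theoretic tools. Theorem \ref{t:block} is proved in Sections \ref{s:low} and \ref{s:form}, and Theorem \ref{t:prod} in Section \ref{s:prod}. Sections \ref{s:er} and \ref{s:pesin} contain the two constructions.

\section{Geometry preparation}\label{s:geo}

Fix $a>0$ and a small $\eps>0$. For a dominated index $i$ write $E=E^{(i)}$ and $F=E^{\widehat{(i)}}$, and use the norm $|v|=\max(|v^E|,|v^F|)$. All choices below are made simultaneously for the dominated indices of $f$ and $f^{-1}$. Statements about a zero bundle are void. Until Section \ref{s:prod} inclusive, $C$ denotes constants that depend only on $M$, $f$ and the splittings.

\subsection{Growth rates}
For a linear map $L$ between Euclidean spaces, let $\Phi(L)$ be the sum of the positive parts of the logarithms of its singular values. This is the logarithm of the norm of $L$ on the exterior algebra, so $\Phi(LL')\le\Phi(L)+\Phi(L')$. The $\frac12$-neighbourhood of the image of the unit ball under $L$ is covered by $Ce^{\Phi(L)}$ unit balls. The functions
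\begin{gather*}
\varphi^+_N=\Phi(e^{-aN}Df^N|_F),\qquad \varphi^-_N=\Phi\big(e^{aN}(Df^N|_E)^{-1}\big),\\
\varphi^0_N=\log\|(Df^N|_E)^{-1}\|
\end{gather*}
are continuous on $\Lambda$ and subadditive in $N$. By Oseledets' theorem their growth rates are, respectively,
\[
\Delta_i^+(a)=\sum_{j>i}(\lambda_j-a)^+d_j,\qquad \Delta_i^-(a)=\sum_{j\le i}(a-\lambda_j)^+d_j,\qquad -\lambda_i .
\]

\begin{lemma}[cf.\ {\cite[Section 8]{ABC}}]\label{l:rate}
Let $\varphi_N$ be one of these sequences and $c$ its growth rate. For all large $N$ and a.e.\ $x$,
\[
\limsup_{n\to\infty}\frac1{nN}\sum_{k<n}\varphi_N(f^{\pm kN}x)\le c+\eps .
\]
\end{lemma}
\begin{proof}
Choose $N_0$ with $\int\varphi_{N_0}\,dm\le N_0(c+\eps/2)$. Subadditivity gives $\varphi_N\le N_0^{-1}\sum_{k<N}\varphi_{N_0}\circ f^k+O(N_0)$. Now apply Birkhoff's theorem to $f^{\pm1}$.
\end{proof}

Fix such an $N$, so large that $\|Df^N|_F\|\,\|(Df^N|_E)^{-1}\|\le\frac1{100}$ and that $\log C\le\eps N$ for the finitely many constants $C$ below. Put $g=f^N$ and drop the subscript of $\varphi_N^*$.

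\subsection{Cones and tubes}
Let $\eta>0$ be small in terms of $N$ and $a$. The \emph{chart at} $c\in\Lambda$ is $\exp_c^{-1}$. By uniform continuity there is a small $r>0$ such that $\varphi^+$ varies by at most $1$ on $r$-balls and the following holds.

\smallskip
\noindent(G) Let $c,c'\in\Lambda$ and $k\in\{-1,0,1\}$, with $g^kB(c,4r)\cap B(c',4r)\neq\emptyset$. On $B(c,4r)$, the map $g^k$ read in the charts at $c$ and $c'$ differs from $J\circ Dg_c^k$ by an $\eta$-Lipschitz map. Here $J$ is linear, sends $E(g^kc)$ and $F(g^kc)$ isometrically onto $E(c')$ and $F(c')$, and is the identity if $c'=g^kc$.
\smallskip

For $x\in\Lambda$ and $y$ near $x$, put $v(x,y)=\exp_x^{-1}y$. We write $y\in\cC(x)$ if $|v(x,y)^F|\le2|v(x,y)^E|$. This is a closed condition. A \emph{tube of thickness $s$ at $c$} is the set of points of $B(c,4r)$ whose coordinates $(e,w)\in E(c)\oplus F(c)$ satisfy $|w-\psi(e)|\le s$, for a given $\frac12$-Lipschitz map $\psi:E(c)\to F(c)$.

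\begin{lemma}\label{l:cone}
Let $x\in\Lambda$, $d(x,y)\le r$, $v=v(x,y)$ and $v'=v(gx,gy)$.
\begin{enumerate}
\item If $y\in\cC(x)$, then $|v'^F|\le\frac1{10}|v'^E|$ and $|v|\le4e^{\varphi^0(x)}|v'|$.
\item If $gy\notin\cC(gx)$, then $y\notin\cC(x)$ and $|v|\ge50e^{\varphi^0(x)}|v'|$.
\item If $x,y$ lie in a tube of thickness $s$ and $d(x,y)\ge Cs$, then $y\in\cC(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|v'-Dg_xv|\le\eta|v|$. Put $\mu=e^{-\varphi^0(x)}$, so that $\|Dg_x|_F\|\le\mu/100$. In (1), $|v|\le2|v^E|$, so $|v'^E|\ge\mu|v^E|/2$ and $|v'^F|\le\mu|v^E|/20$. In (2), $y\notin\cC(x)$ by (1), and $|v'|=|v'^F|\le\mu|v|/50$. In (3), the difference $w$ of the coordinates of $x$ and $y$ satisfies $|w^F|\le\frac12|w^E|+2s$, and hence $|w^F|\le|w^E|$. Apply (G) with $k=0$.
\end{proof}

\begin{lemma}[Cutting a tube]\label{l:cut}
Let $T$ be a tube of thickness $s$ at $c$, and let $c'\in\Lambda$. Then $gT\cap B(c',4r)$ is covered by at most $Ce^{\varphi^+(c)}$ tubes of thickness $e^{aN}s$ at $c'$.
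\end{lemma}
\begin{proof}
We may assume that this set is nonempty. In the charts, $g=L+R$ with $L=J\circ Dg_c$. Extend $R$ to a $C\eta$-Lipschitz map on $T_cM$. By domination, the usual graph transform sends the graph of $\psi$ onto the graph of a $\frac12$-Lipschitz map $\psi'$. A point $(e,\psi(e)+w)$ with $|w|\le s$ is sent to a point $(e',\psi'(e')+w')$ with $|w'-Lw|\le C\eta s$. These vectors $w'$ are covered by $Ce^{\varphi^+(c)}$ balls of radius $e^{aN}s$. If $w_l$ are the centres, take the tubes around the graphs of $\psi'+w_l$.
\end{proof}

\section{Partial entropy}\label{s:part}

For a finite partition $\cA$ and a measurable partition $\zeta$, put $I(\cA\mid\zeta)(x)=-\log m^\zeta_x(\cA(x))$. We omit $\zeta$ when it is trivial. Estimates involving $o(n)$ hold at almost every point.

\begin{lemma}\label{l:info}
Let $\cA_n$ be finite partitions and $\zeta_n\prec\zeta_n'$ measurable partitions.
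\begin{enumerate}
\item If $w_n\ge0$ and $\sup_n\int w_n\,dm<\infty$, then $\log w_n\le o(n)$.
\item $I(\cA_n\mid\zeta_n')\le I(\cA_n\mid\zeta_n)+o(n)$.
\item Let $G$ be measurable, and let $\#_n(x)$ be the number of $A\in\cA_n$ with $m_x^{\zeta_n}(A\cap G)>0$. Then $I(\cA_n\mid\zeta_n)\le\log\#_n+o(n)$ on $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Markov's inequality and Borel--Cantelli, $w_n\le n^2$ eventually. For (2), take $w_n(x)=m_x^{\zeta_n}(\cA_n(x))/m_x^{\zeta_n'}(\cA_n(x))$. For (3), take $w_n(x)=1_G(x)/\big(\#_n(x)\,m_x^{\zeta_n}(\cA_n(x))\big)$. Integrating first over the atoms of $\zeta_n'$, respectively $\zeta_n$, gives $\int w_n\,dm\le1$.
\end{proof}

Choose a finite partition $\cP$ of diameter less than $r$, with $h_m(f,\cP)\ge h_m(f)-\eps$, such that $\sum_nm(B(\partial\cP,e^{-\theta n}))<\infty$ for all $\theta>0$. Such partitions are obtained from balls with generic radii \cite[Proposition 3.2]{LS}. Put
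\[
\cP^-=\bigvee_{k\ge0}f^k\cP,\qquad \cX_n=\bigvee_{k=0}^{nN}f^{-k}\cP,\qquad \xi_i(x)=\cP^-(x)\cap W^i(x).
\]
Then $\xi_q\prec\xi_p$ for $p<q$. Let $\Gamma\subset\Lambda$ be an invariant set of full measure on which the almost sure statements above hold.

\begin{lemma}\label{l:sub}
Let $i$ be dominated and $x\in\Gamma$.
\begin{enumerate}
\item A point $y\in\cP^-(x)$ lies in $\xi_i(x)$ if and only if $g^{-k}y\in\cC(g^{-k}x)$ for all $k\ge0$.
\item $\Gamma\cap\xi_i(x)$ lies in a tube of thickness $0$ at any $c\in\Lambda\cap B(x,3r)$.
\item $\xi_i$ is subordinate to $W^i$, and $I(\cX_n\mid\xi_i)=nNh_i+o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $i=0$ is trivial.

(1) If the cone condition always holds, Lemmas \ref{l:rate} and \ref{l:cone}(1) show that the backward orbits approach each other at rate at least $\lambda_i-2\eps>\lambda_{i+1}^+$. So $y\in W^i(x)$. If the condition fails once, Lemma \ref{l:cone}(2) bounds $d(g^{-k}x,g^{-k}y)$ below by a positive multiple of $50^k\|Dg_x^{-k}|_E\|=50^ke^{-kN\lambda_i+o(k)}$. So $y\notin W^i(x)$.

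(2) By (1) and Lemma \ref{l:cone}(1), we have $|v(y,z)^F|\le\frac1{10}|v(y,z)^E|$ for $y\in\Gamma\cap\xi_i(x)$ and $z\in\xi_i(x)$. Use (G) and Kirszbraun's extension theorem.

(3) By Lusin's theorem, $\Gamma$ is exhausted modulo a null set by increasing compact sets on which the past $\cP$-itinerary is continuous. On each of them the relation $y\in\xi_i(x)$ is closed, by (1), and so has a compact metrizable quotient. Hence $\xi_i$ is measurable. The choice of $\cP$ makes $d(f^{-n}x,\partial\cP)$ subexponential for a.e.\ $x$. Together with \eqref{e:loc}, this shows that $\xi_i(x)$ contains a leaf neighbourhood of $x$.

Clearly $f^{-1}\xi_i=\xi_i\vee f^{-1}\cP$. By Lemma \ref{l:cone}(1), the diameter of $\xi_i(x)\cap\cX_n(x)$ tends to zero. So $\xi_i$ is subordinate, and $h_i=H(f^{-1}\cP\mid\xi_i)$. The chain rule gives
\[
I(\cX_n\mid\xi_i)=\sum_{k<nN}I(f^{-1}\cP\mid\xi_i)\circ f^k,
\]
and Birkhoff's theorem finishes the proof.
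\end{proof}

Let $c_0\in(0,\frac12)$ be a constant, to be fixed in Section \ref{s:form}. Let $\cD_n$ be the Voronoi partition of a maximal $\frac{c_0}2e^{-anN}$-separated set. Its atoms have diameter at most $c_0e^{-anN}$. A set of diameter $O(e^{-anN})$ meets $O(1)$ of them.

\begin{lemma}\label{l:ball}
Uniformly for $a(n-1)N\le t\le anN$,
\[
\ell_i(x,t)=I(\cD_n\mid\xi_i)+o(n),\qquad \ell(x,t)=I(\cD_n)+o(n).
\]
\end{lemma}
\begin{proof}
The slope bound in the proof of Lemma \ref{l:sub}(2) shows that the points of $\Gamma\cap\xi_i(x)$ close to $x$ lie in the local leaf through $x$. So, for large $n$, the ball $B^i(x,e^{-t})$ contains $\Gamma\cap\xi_i(x)\cap\cD_n(x)$. It is contained in the union $D^*(x)$ of the atoms within distance $e^{-a(n-1)N}$ of $\cD_n(x)$. Each atom belongs to boundedly many such unions. Hence $\int m^i_x(D^*(x))/m_x^i(\cD_n(x))\,dm$ is bounded, and Lemma \ref{l:info}(1) applies. The proof for $\ell$ is the same.
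\end{proof}

\section{Lower bound for transverse entropy}\label{s:low}

\begin{proposition}\label{p:low}
If $p<q$ are dominated and $a>0$, then almost everywhere
\[
a\limsup_{t\to\infty}\frac{\ell_q-\ell_p}t\le h_q-h_p+\Delta_q^-(a).
\]
\end{proposition}
\begin{proof}
Use the splitting at $q$, and let $Z=\Gamma\cap\xi_q(x)\cap\cX_n(x)$. For $0\le k\le n$, the set $g^kZ$ lies in $\xi_q(g^kx)$. In the chart at $g^kx$ it is therefore a $\frac12$-Lipschitz graph over a subset of $E$. We cover this subset by balls of radius $r_k=e^{-a(n-k)N}$.

For $k=n$ one ball suffices. By (G), two points of $g^{k+1}Z$ whose $E$-coordinates differ by $w$ have preimages whose $E$-coordinates differ by $(Dg|_E)^{-1}w$, up to an error $\eta|w|$. So each ball of radius $r_{k+1}$ gives rise to at most $Ce^{\varphi^-(g^kx)}$ balls of radius $r_k$. Each ball at level $0$ accounts for $O(1)$ atoms of $\cD_n$. By Lemmas \ref{l:rate} and \ref{l:info}(3),
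\[
I(\cD_n\mid\cX_n\vee\xi_q)\le nN(\Delta_q^-(a)+C\eps)+o(n).
\]
The chain rule gives
\begin{align*}
I(\cD_n\mid\xi_q)&=I(\cX_n\mid\xi_q)+I(\cD_n\mid\cX_n\vee\xi_q)-I(\cX_n\mid\cD_n\vee\xi_q),\\
I(\cD_n\mid\xi_p)&\ge I(\cX_n\mid\xi_p)-I(\cX_n\mid\cD_n\vee\xi_p).
\end{align*}
Subtract, and compare the two last terms by Lemma \ref{l:info}(2). With Lemma \ref{l:sub}(3) we obtain
\[
I(\cD_n\mid\xi_q)-I(\cD_n\mid\xi_p)\le nN(h_q-h_p+\Delta_q^-(a)+C\eps)+o(n).
\]
Apply Lemma \ref{l:ball} and let $\eps\to0$. This is legitimate because $\ell_p$ and $\ell_q$ depend on our choices only up to $O(1)$.
\end{proof}

\section{Entropy formulas}\label{s:form}

\subsection{Counting cylinders in a tube}
The following estimate is the main step. It uses domination at one index only.

\begin{proposition}\label{p:tube}
Let $p$ be dominated and $0<a<\lambda_p-5\eps$. If $c_0$ is small enough, then
\[
I(\cX_n\mid\cD_n)+I(\cD_n\mid\xi_p)\le nN(h_p+\Delta_p^+(a)+C\eps)+o(n).
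\]
\end{proposition}
\begin{proof}
Use the splitting at $p$.

\emph{Step 1: predicting the next symbols.}
Let $\cQ=\bigvee_{k=1}^Nf^{-k}\cP$ and $\sigma=\eps/\#\cQ$. Put $\pi_y(Q)=m^p_y(Q)$ for $Q\in\cQ$. The vector $\pi_y$ is constant on the atoms of $\xi_p$, and
\begin{equation}\label{e:chain}
-\sum_{k<n}\log\pi_{g^ky}\big(\cQ(g^ky)\big)=I(\cX_n\mid\xi_p)(y).
\end{equation}
Choose a compact set $K\subset\Gamma$ on which $\pi$ and the past $\cP$-itinerary are continuous, with $m(M\setminus K)\log(1/\sigma)<\eps$.

We claim that there are $l\ge1$ and $s>0$ with the following property. Suppose that $y,z\in K$ have the same $\cP$-itinerary during the times $[-lN,0]$, and that for each $0\le j\le l$ the points $g^{-j}y$, $g^{-j}z$ lie in a common tube of thickness at most $s$. Then
\begin{equation}\label{e:pred}
\pi_y(Q)\le\pi_z(Q)+\sigma\qquad\text{for all }Q\in\cQ.
\end{equation}
Otherwise, take a convergent sequence of counterexamples with $l\to\infty$ and $s\to0$. The limit points $y,z\in K$ satisfy $z\in\cP^-(y)$ and $\pi_y\ne\pi_z$. By Lemma \ref{l:cone}(3), $g^{-j}z\in\cC(g^{-j}y)$ for all $j$. Lemma \ref{l:sub}(1) then gives $z\in\xi_p(y)$, a contradiction.

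By Egorov's theorem, there are sets $G\subset\Gamma$ of measure arbitrarily close to $1$ on which, for all $n\ge n_0(G)$,
\begin{gather*}
I(\cX_n\mid\xi_p)(y)\le nN(h_p+\eps),\qquad \sum_{k<n}\varphi^+(g^ky)\le nN(\Delta_p^+(a)+2\eps),\\
\sum_{k<n}\varphi^0(g^ky)\le nN(-\lambda_p+2\eps),\\
\big(l+\#\{k<n:g^ky\notin K\}\big)\log(1/\sigma)\le2\eps nN .
\end{gather*}
The third condition is omitted if $p=0$. For the fourth, we bound the visits of the $g$-orbit by those of the $f$-orbit. It suffices to prove the proposition on such a set $G$.

\emph{Step 2: a tree of tubes.}
In each atom $P\in\cP$ meeting $\Lambda$, fix a point $c(P)\in P\cap\Lambda$. Fix $x\in\Gamma$ and a large $n$, and put $s_k=se^{-a(n-k)N}$. Let $Y$ be the union of the atoms of $\cD_n$ that meet $\Gamma\cap\xi_p(x)$. If $c_0\le s/C$, Lemma \ref{l:sub}(2) shows that each nonempty set $Y\cap P\cap\Lambda$ lies in a tube of thickness $s_0$ at $c(P)$. These pairs, consisting of $P$ and its tube, are the roots of our tree.

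A node of depth $k$ consists of an atom $X\in\cX_k$ and a tube $T$ of thickness $s_k$ at $c(P)$, where $P\in\cP$ contains $g^kX$. Its children are the pairs $(X\cap g^{-k}Q,T')$. Here $Q\in\cQ$ is such that $X\cap g^{-k}Q$ meets $\Lambda$, and $T'$ ranges over the cover of Lemma \ref{l:cut} at the marked point of the atom containing $gQ$. For each $Q$ there are at most $b(P)=Ce^{\varphi^+(c(P))}$ choices of $T'$.

A point $y\in\Gamma$ \emph{follows} the node if $y\in X$ and, for each $j\le k$, the point $g^jy$ lies in the tube of the ancestor of depth $j$. Every $y\in Y\cap\Gamma$ follows some node of depth $n$.

\emph{Step 3: weights.}
Consider a node of depth $k$. If $k\ge l$ and the node has a follower $z$ with $g^kz\in K$, choose one and put $w(Q)=\pi_{g^kz}(Q)+\sigma$. Otherwise put $w(Q)=\sigma$. Give weight $w(Q)/b(P)$ to each edge with label $Q$. The edges leaving a node have total weight at most $1+\eps$. The weight of a node is the product of the weights along the path leading to it. So the nodes of depth $n$ have total weight at most $\#\cP\cdot e^{\eps n}$.

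Let $y\in Y\cap G$ follow a node of depth $n$. Along its path, $w(\cQ(g^ky))$ is always at least $\sigma$. By \eqref{e:pred}, it is at least $\pi_{g^ky}(\cQ(g^ky))$ whenever $k\ge l$ and $g^ky\in K$. By \eqref{e:chain} and the choice of $G$, the node has weight at least $e^{-nN(h_p+\Delta_p^+(a)+C\eps)}$. Distinct atoms of $\cX_n$ give distinct nodes. Hence, for large $n$ and uniformly in $x$,
\begin{equation}\label{e:count}
\#\{X\in\cX_n:X\cap Y\cap G\ne\emptyset\}\le e^{nN(h_p+\Delta_p^+(a)+C\eps)} .
\end{equation}

\emph{Step 4: from tubes to balls.}
Two points $y,z\in X\cap Y\cap G$ lie in one root tube. If $d(y,z)\ge Cs_0$, which requires $p\ge1$, then $z\in\cC(y)$. Applying Lemma \ref{l:cone}(1) $n$ times then gives $d(y,z)\le e^{-nN(\lambda_p-4\eps)}$, which is smaller than $Cs_0$ for large $n$. Thus $X\cap Y\cap G$ has diameter at most $Cs_0$ and meets $O(1)$ atoms of $\cD_n$.

For $D\in\cD_n$, let $\#(D)$ be the number of atoms of $\cX_n$ meeting $D\cap G$. By \eqref{e:count},
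\[
\int\frac{\#(\cD_n(y))}{m^p_x(\cD_n(y))}\,dm^p_x(y)\le\sum_{D\subset Y}\#(D)\le O(1)\,e^{nN(h_p+\Delta_p^+(a)+C\eps)} .
\]
Integrate in $x$ and apply Lemma \ref{l:info}(1). This bounds $\log\#(\cD_n(\cdot))+I(\cD_n\mid\xi_p)$ by the right-hand side of the proposition. Finally, Lemma \ref{l:info}(3) gives $I(\cX_n\mid\cD_n)\le\log\#(\cD_n(\cdot))+o(n)$ on $G$.
\end{proof}

\subsection{Upper bound for transverse entropy}
For any measurable partition $\zeta$, the chain rule and Lemma \ref{l:info}(2) give
\begin{equation}\label{e:split}
I(\cX_n\mid\zeta)\le I(\cD_n\mid\zeta)+I(\cX_n\mid\cD_n)+o(n).
\end{equation}
Take $\zeta=\xi_q$. Apply Proposition \ref{p:tube} and Lemmas \ref{l:sub}(3) and \ref{l:ball}, and let $\eps\to0$. We find, for $0<a<\lambda_p$ and almost everywhere,
\begin{equation}\label{e:up}
h_q-h_p\le\Delta_p^+(a)+a\liminf_{t\to\infty}\frac{\ell_q-\ell_p}t .
\end{equation}

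We also need the following result of \cite[Theorem 1.2]{T3}, which now has a short proof.

\begin{corollary}\label{c:hu}
If $u$ is dominated, then $h_u=h_m(f)$.
\end{corollary}
\begin{proof}
We have $h_u=H(f^{-1}\cP\mid\xi_u)\le H(f^{-1}\cP\mid\cP^-)\le h_m(f)$. Conversely, take $\zeta$ trivial in \eqref{e:split} and $p=u$ in Proposition \ref{p:tube}. Here $\Delta_u^+(a)=0$ and $I(\cD_n)\le anN\dim M+o(n)$. The Shannon--McMillan--Breiman theorem gives $h_m(f)\le h_u+a\dim M+C\eps$. Let $\eps\to0$ and then $a\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:block}}
Apply Proposition \ref{p:low} and \eqref{e:up} for rational $a$, and then for all $a$ by continuity. Put $h=h_q-h_p$. For a.e.\ $x$, every accumulation point $\delta$ of $(\ell_q-\ell_p)/t$ satisfies
\begin{equation}\label{e:poly}
-\sum_{p<j\le q}(a-\lambda_j)^+d_j\le h-a\delta\le\sum_{p<j\le q}(\lambda_j-a)^+d_j
\end{equation}
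for all $a\in(\lambda_{q+1}^+,\lambda_p)$. Let $\Pi\subset\R^2$ be the sum of the segments $[0,d_j]\cdot(1,\lambda_j)$ over $p<j\le q$. We must show that $(\delta,h)\in\Pi$.

The two bounds in \eqref{e:poly} are the minimum and maximum of $(\delta',h')\mapsto h'-a\delta'$ on $\Pi$. If $q>p+1$, then $\Pi$ is a convex polygon whose edges have slopes $\lambda_j$. It is therefore cut out by the inequalities \eqref{e:poly} with $a=\lambda_j$. If $q=p+1$, the value $a=\lambda_q$ gives $h=\lambda_q\delta$, and a slightly smaller $a$ gives $0\le\delta\le d_q$. \qed

\section{Proof of Theorem \ref{t:prod}}\label{s:prod}

Let $a>0$ be smaller than the absolute values of all nonzero exponents. Let $\xi_s$ and $\cX_n^-$ be the partitions $\xi_u$ and $\cX_n$ of $f^{-1}$. Then $\cX_n\prec\xi_s$. Put $h=h_m(f)$. By Corollary \ref{c:hu} and its proof, $h_m(f,\cP)=h$, and each of
\[
I(\cX_n),\quad I(\cX_n^-),\quad I(\cX_n\mid\xi_u),\quad I(\cX_n^-\mid\xi_s)
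\]
equals $nNh+o(n)$. By Lemma \ref{l:info}(2), so does $I(\cX_n^-\mid\cX_n)$. Hence the chain rule gives
\begin{equation}\label{e:two}
\begin{split}
I(\cD_n)={}&2nNh+I(\cD_n\mid\cX_n\vee\cX_n^-)\\&-I(\cX_n\mid\cD_n)-I(\cX_n^-\mid\cD_n\vee\cX_n)+o(n).
\end{split}
\end{equation}

By Lemma \ref{l:info}(2) and Proposition \ref{p:tube}, applied to $f$ and to $f^{-1}$, the two subtracted terms are at most $nN(h+C\eps)-I(\cD_n\mid\xi_*)+o(n)$, with $*=u$ and $*=s$ respectively. This gives the lower bound in the theorem.

In the other direction, Lemma \ref{l:info}(2) bounds these terms below, up to $o(n)$, by $I(\cX_n\mid\cD_n\vee\xi_u)$ and $I(\cX_n^-\mid\cD_n\vee\xi_s)$. By the chain rule, they are thus at least $nNh-I(\cD_n\mid\xi_*)-o(n)$. It remains to show that
\begin{equation}\label{e:cen}
I(\cD_n\mid\cX_n\vee\cX_n^-)\le anN\dim E^c+o(n).
\end{equation}

Let $G$ be a set on which Lemma \ref{l:rate} holds uniformly for the functions $\varphi^0$ of $f$ and $f^{-1}$, with $2\eps$ in place of $\eps$. Let $y,z\in G$ lie in one atom of $\cX_n\vee\cX_n^-$, with $d(y,z)\ge e^{-anN}$ and $n$ large. By Lemma \ref{l:cone}(1), $v=v(y,z)$ lies in neither the unstable nor the stable cone:
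\[
|v^c+v^s|\ge2|v^u|,\qquad |v^u+v^c|\ge2|v^s| .
\]
Hence $|v|\le C|v^c|$. By (G), the part of the atom in $G$ is covered by $O(e^{anN\dim E^c})$ balls of radius $e^{-anN}$. Lemma \ref{l:info}(3) gives \eqref{e:cen}. Now apply Lemma \ref{l:ball} and let $\eps\to0$. \qed

\begin{proof}[Proof of Corollary \ref{c:full}]
By Theorem \ref{t:block} with $(p,q)=(0,u)$ and Corollary \ref{c:hu}, $\od_u=\dim E^u$ if and only if $h_m(f)=\sum_{j\le u}\lambda_jd_j$. In that case $\ud_u=\od_u$. Apply this to $f^{-1}$ as well, and use Theorem \ref{t:prod}.
\end{proof}

\section{The Eckmann--Ruelle conjecture and Theorem \ref{t:er}}\label{s:er}

Fix integers $L_1>\dots>L_q\ge1$ with $q\ge2$, multiplicities $d_j$, and an integer $1\le H\le\sum L_jd_j$. Put $d=\sum d_j$. Divide the coordinate directions $e_\alpha$ of $\R^d$ into types, with $d_j$ directions of type $j$, and put $L(\alpha)=L_j$ for $\alpha$ of type $j$. Let $b\ge100d$ be an integer, and put
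\[
\A=\{k\in\Z:|k|\le b/(20\sqrt d)\},\qquad \kappa=\log\#\A/\log b .
\]
Then $|a|\le b/20$ for $a\in\A^d$, and $\kappa\to1$ as $b\to\infty$. We consider points $\sum_{t\ge0}b^{-t}R_ta_t$ with $a_t\in\A^d$ and $R_t$ orthogonal. The \emph{site} $(\alpha,t)$, of \emph{depth} $t$, carries the $\alpha$-th entry of $a_t$. In this section and the next, $C$ denotes absolute constants.

\subsection{Rotating digits}

\begin{lemma}\label{l:rot}
Let $R_t,R_t'$ be orthogonal matrices with $\|R_t-R_t'\|\le\theta$. Suppose that $R_t=R_t'$ for $t<t_0$ and for all large $t$. There is a smooth compactly supported $U:\R^d\to\R^d$, with $|U|\le C\theta b^{1-t_0}$ and $\|DU\|\le C\theta b$, such that at every point $z=\sum b^{-t}R_ta_t$,
\[
z+U(z)=\sum b^{-t}R_t'a_t,\qquad DU(z)=0 .
\]
\end{lemma}
\begin{proof}
To each word $a_0\dots a_t$ attach the ball with centre $\sum_{s\le t}b^{-s}R_sa_s$ and radius $\frac25b^{-t}$. Its \emph{core} is the concentric ball of half the radius. The balls of the extensions of a word lie in the interior of its core, and the balls of distinct words of the same length are disjoint. For each word take a bump function supported in its ball and equal to $b^{-t}(R_t'-R_t)a_t$ on its core. Let $U$ be their sum, which is finite. The derivatives of the summands have norm at most $C\theta b$. They are supported in disjoint shells, and these shells avoid all the points $z$.
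\end{proof}

\subsection{The diffeomorphism and the measure}
Define words
\[
W_0=1,\qquad W_k=0^{l_k}W_{k-1}^{M_k},
\]
with $l_k,M_k$ to be chosen. Let $Q_k$ be the length of $W_k$, let $A_k=M_1\cdots M_k$ be its number of ones, and put $n_k=l_1+\dots+l_k$. The ratios $l_k/Q_k$ will have a small sum.

Cutting and stacking then gives the usual rank-one shift-invariant measure $\nu$ on $\{0,1\}^\Z$. It is ergodic and has zero entropy. The coordinate $0$ lies in a copy of $W_k$ with probability at least $1-\sum_{j>k}l_j/Q_j$, and its position in that copy is uniform. The frequency of ones is $\beta=\lim A_k/Q_k$, which is as close to $1$ as we wish. We call the initial word $0^{l_k}$ of $W_k$ a \emph{block of level $k$}. A zero belongs to such a block exactly when its distance to the next $1$ lies in $(n_{k-1},n_k]$.

For each $k$ we will choose a finite set $J_k$ of depths, all at least $t_k$, and a pair of directions for each $t\in J_k$. Let $R_{k,t}(\theta)$ be the rotation by $\theta\pi/2$ in the plane of that pair, and the identity if $t\notin J_k$. Thus $R_{k,t}(1)$ \emph{swaps} two digits, up to sign.

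\emph{The horseshoe.}
Fix a set $\cE$ of $H$ sites $(\alpha,t)$ with $t<L(\alpha)$. Our symbols are $\ast$ and the elements $c\in\A^\cE$. Put
\[
S_\ast(z)=z/b,\qquad S_c(z)=\sum_\alpha b^{-L(\alpha)}z_\alpha e_\alpha+\sum_{(\alpha,t)\in\cE}b^{-t}c_{\alpha,t}e_\alpha .
\]
These maps send $\mathsf B=[-b/5,b/5]^d$ into its interior. The boxes $S_c\mathsf B$ are disjoint: in some direction $\alpha$ two of them have centres at least $b^{1-L(\alpha)}$ apart, while their width is $\frac25b^{1-L(\alpha)}$.

Let $\sigma_\ast(x)=(x+1)/5$ and $\sigma_c(x)=(x+3)/5$ for all $c$. For each symbol $s$, let $\tau_s:[0,1]\to(0,1)$ be an increasing affine map. We take these with a common slope and disjoint images. Define
\[
f_0=\sigma_s^{-1}\times S_s^{-1}\times\tau_s\qquad\text{near }\ \sigma_s[0,1]\times S_s\mathsf B\times[0,1].
\]
These boxes are disjoint, and so are their images. By the disc theorem, $f_0$ extends to a compactly supported smooth diffeomorphism of $\R^{d+2}$, and hence to any manifold of dimension $d+2$.

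\emph{The perturbation.}
For $j=n_{k-1}+i$ with $1\le i\le l_k$, Lemma \ref{l:rot} gives a map $U_j$ such that $\id+U_j$ sends
\[
\sum_tb^{-t-i}R_{k,t}\big(\tfrac i{l_k}\big)a_t\qquad\text{to}\qquad\sum_tb^{-t-i}R_{k,t}\big(\tfrac{i-1}{l_k}\big)a_t .
\]
Let $\chi$ be a smooth function supported in $[\frac12,\frac9{10}]$ and equal to $1$ near $[\frac35,\frac45]$. Let $\tilde\chi$ be a smooth compactly supported function equal to $1$ near $[0,1]$. Put
\[
U(x,z,y)=\Big(0,\ \tilde\chi(y)\sum_{j\ge1}\chi(\sigma_\ast^{-j}x)U_j(z),\ 0\Big),\qquad f=f_0\circ(\id+U).
\]
The summands have disjoint supports. Those of level $k$ have $C^1$ norm at most $Cb/l_k+C5^{n_k}b^{1-t_k}$. We take $l_k$ and $t_k$ so large that this is at most $2^{-k}/10$. Then $U$ is $C^1$ and $f$ is a $C^1$ diffeomorphism.

\emph{The measure.}
Let $\omega$ have law $\nu$, and let $(c_n)_{n\in\Z}$ be independent uniform elements of $\A^\cE$, independent of $\omega$. Put $s_n=c_n$ if $\omega_n=1$, and $s_n=\ast$ otherwise. This process is ergodic, with entropy $h=\beta H\log\#\A$. We define digit arrays $a(n)$ by a backward recursion.
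\begin{itemize}
\item If $\omega_n=1$, then $a_{\alpha,t+L(\alpha)}(n)=a_{\alpha,t}(n+1)$. The sites with $t<L(\alpha)$ carry the entries of $c_n$ on $\cE$, and zero off $\cE$.
\item If $[n,n+l_k)$ is a block of level $k$, then $a_{t+l_k}(n)=R_{k,t}(1)a_t(n+l_k)$, and $a_t(n)=0$ for $t<l_k$.
\end{itemize}
Every backward step increases depths, so each entry is determined after finitely many steps. At these times put $z_n=\sum b^{-t}a_t(n)$. Inside a block of level $k$ with $i$ steps remaining, put
\[
z_n=\sum_t b^{-t-i}R_{k,t}(i/l_k)\,a_t(n+i).
\]
Let $x_n,y_n\in[0,1]$ be determined by $x_n=\sigma_{s_n}x_{n+1}$ and $y_{n+1}=\tau_{s_n}y_n$.

By construction, $(x_n,z_n,y_n)$ is an orbit of $f$ with itinerary $(s_n)$. The law $m$ of $(x_0,z_0,y_0)$ is therefore invariant and ergodic, with entropy $h$. Since $DU=0$ on $\supp m$, the derivative $Df$ is diagonal there. It expands $z$ by at least $b$, expands $x$ by $5$, and contracts $y$. So $\supp m$ is uniformly hyperbolic. The positive exponents are
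\[
\lambda_j=(\beta L_j+1-\beta)\log b\quad(j\le q),\qquad\lambda_{q+1}=\log5,
\]
and the indices $q$ and $q+1$ are dominated.

The map $f^{-1}$ contracts the discs $\{x\}\times\mathsf B\times\{y\}$ by a factor at most $2/b$, and the discs $[0,1]\times\mathsf B\times\{y\}$ by a factor at most $2/5$. So these are local leaves of $W^q$ and $W^{q+1}$. The coordinate $y_0$ codes the past symbols. Since $\nu$ has zero entropy, $y_0$ determines $\omega$, and hence $x_0$, almost surely. Thus on both leaves the conditional measure is the law of $z_0$ given $\omega$. In particular $\ell_{q+1}=\ell_q+O(1)$. Theorem \ref{t:block} and Corollary \ref{c:hu} give $h_q=h_{q+1}=h$.

Given $\omega$, we have $z_0=\sum b^{-t}R_ta_t$ with fixed orthogonal $R_t$. Each digit is either identically zero or, up to sign, an entry of some $c_n$. In the second case we call its site \emph{occupied}. Distinct occupied sites carry independent digits. Let $N(\omega,T)$ be the number of occupied sites of depth at most $T$. Two such points are within distance $b^{-T}/4$ exactly when their digits agree up to depth $T$. Hence
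\begin{equation}\label{e:mass}
\ell_q(\cdot\,,T\log b+\log4)=\kappa\,N(\omega,T)\log b+O(1).
\end{equation}

\subsection{Choice of the swaps}
Let $\Delta=2\prod_{j<j'}(L_j-L_{j'})$. We always take $l_k\equiv1\pmod\Delta$, and $M_k$ a positive power of $\Delta$. During one word $W_k$, a direction of type $j$ is shifted by
\[
V_{k,j}=Q_k+(L_j-1)A_k\equiv1\pmod\Delta .
\]
All prime factors of $V_{k,j}-V_{k,j'}$ divide $\Delta$. So $V_{k,1},\dots,V_{k,q}$ are pairwise coprime.

At stage $k$ we choose $l_k$, $M_k$, $t_k$, $J_k$ and a depth $T_k$, in this order. Choose $M_k$ so large that $(l_k+T_{k-1}+n_{k-1}+2)/Q_k$ is a small multiple of $2^{-k}$, where $T_0=n_0=0$. Choose $t_k$ larger than $V_{k,1}$ plus every depth in $J_1\cup\dots\cup J_{k-1}$, and large enough for the $C^1$ estimate above.

Consider the periodic sequence $W_k^\infty$ at the times when a block of level $k$ ends. The set of occupied sites is the same at all these times. Going back one period acts on the sites of depth at least $t_k$ as follows. It first performs the swaps of level $k$, and then moves $(\alpha,t)$ to $(\alpha,t+V_{k,j})$, where $j$ is the type of $\alpha$.

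Call $(\alpha,t\bmod V_{k,j})$ a \emph{slot} of type $j$. Without swaps of level $k$, each slot would be entirely occupied or entirely empty below depth $t_k$. The number of occupied slots would be the number of digits that pass depth $t_k$ in one period. By periodicity this is the number inserted in one period, namely $HA_k$.

A swap at depth $t$ exchanges the contents of two slots at all greater depths. By the Chinese remainder theorem, any two slots of different types can be exchanged at arbitrarily large depths. These transpositions generate all permutations of the slots, since $q\ge2$. So finitely many swaps at increasing depths make any prescribed set of $HA_k$ slots the occupied one at all large depths.

For odd $k$ we fill the slots in the order of types $1,\dots,q$. For even $k$ we use the opposite order. If $g_{k,j}V_{k,j}$ slots of type $j$ are filled, then
\[
0\le g_{k,j}\le d_j,\qquad\sum_jg_{k,j}\frac{V_{k,j}}{Q_k}=\frac{HA_k}{Q_k}.
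\]
Now $V_{k,j}/Q_k\to\lambda_j/\log b$ and $HA_k/Q_k\to h/(\kappa\log b)$. Hence $\sum_jg_{k,j}$ tends to $D^-(h/\kappa)$ along odd $k$, and to $D^+(h/\kappa)$ along even $k$.

Finally, choose $T_k\ge k$ so large that $N(\omega,T_k)/T_k$ is within $1/k$ of $\sum_jg_{k,j}$ for all shifts $\omega$ of $W_k^\infty$. This is possible because these counts differ by a bounded amount from the count at the end of a block of level $k$.

\subsection{Proof of Theorem \ref{t:er}}
By the choice of $M_{k+1}$ and Borel--Cantelli, for $\nu$-a.e.\ $\omega$ and all large $k$, the word $\omega_0\dots\omega_{T_k+n_k+1}$ occurs in $W_k^\infty$. Such a word determines the occupied sites up to depth $T_k$. So \eqref{e:mass} gives
\[
\ud_q\le\kappa D^-(h/\kappa),\qquad\od_q\ge\kappa D^+(h/\kappa).
\]

For (a), take $q=2$, $d_1=d_2=1$, $(L_1,L_2)=(2,1)$ and $H=1$. Then $h/\kappa=\beta\log b\le\lambda_2$, so the two bounds are $h/\lambda_1$ and $h/\lambda_2$. By Theorem \ref{t:block} they are equalities. Theorem \ref{t:block} for $f^{-1}$ shows that $\ell_s/t$ converges. By Theorem \ref{t:prod}, $\ell/t$ does not.

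For (b), take $L_j=\lceil S\lambda_j^*\rceil$ and $H=\lceil Sh^*\rceil$ with $S$ large. Then take $b$ large and $\beta$ close to $1$. The functions $D^\pm$ are continuous in $(\lambda_1,\dots,\lambda_q,h)$ and invariant under scaling of this vector, which gives the result. \qed

\section{Pesin's entropy formula and Theorem \ref{t:pesin}}\label{s:pesin}

We write $|X|$ for the area of $X$. For $A\in SL(2,\R)$ we have $\|A^{-1}\|=\|A\|\ge1$ and $\|A^{-1}-I\|=\|A-I\|$. A \emph{twist} rotates each circle of a round disc or annulus by an angle that depends smoothly on the circle. Twists preserve area and have zero entropy.

\subsection{Growth from small rotations}

\begin{lemma}\label{l:ctrl}
Let $R$ be a closed parallelogram, $v$ a continuous nonvanishing vector field on $R$, $A\in SL(2,\R)$ and $0<\delta<\frac1{10}$. There is a smooth area-preserving diffeomorphism $\phi$, supported in the interior of $R$, with $\|D\phi-I\|\le\delta$ and
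\[
\frac1{|R|}\int_R\log\frac{|A\,D\phi\,v|}{|v|}\ge(1-4\delta)\log\|A\|-C\log\frac1\delta .
\]
\end{lemma}
\begin{proof}
Put $\theta=\delta^2/C$. Fill a proportion $1-\delta$ of $R$ by finitely many disjoint round discs, on each of which the direction of $v$ varies by at most $\theta/4$. On each disc let $\phi$ be a compactly supported twist that rotates by $0$ or by $\theta$ a concentric disc of relative area $1-\delta$. We can arrange $\|D\phi-I\|\le\delta$.

For one of the two angles, $D\phi\,v$ stays at angle at least $\theta/4$ from the most contracted direction of $A$ on the inner disc. With that choice, $|A\,D\phi\,v|\ge\theta\|A\||v|/C$ on a proportion at least $1-2\delta$ of $R$. Everywhere else, $|A\,D\phi\,v|\ge|v|/(2\|A\|)$.
\end{proof}

\subsection{Towers}
A \emph{tower} is a triple $(F,B,n)$ of the following kind. The map $F$ is a smooth area-preserving diffeomorphism of $\R^2$, compactly supported in the open unit disc. The set $B$ is a smoothly embedded closed rectangle in that disc. The \emph{levels} $F^jB$, $0\le j<2n$, are disjoint, and $F^{2n}=\id$ on $B$. Let $T$ be the union of the levels. The \emph{growth} of the tower is
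\[
G=\frac1{n|B|}\int_B\log\|DF^n\| .
\]

\begin{proposition}\label{p:step}
Given a tower $(F,B,n)$ and a small $\delta>0$, there is a tower $(F',B',n')$ with $B'\subset B$ and $n'\ge2n$ such that:
\begin{enumerate}
\item $F'=F$ outside $T$, and $F'$ permutes the levels of $T$ as $F$ does;
\item $\|DF'-DF\|_\infty\le C\delta\|DF\|_\infty$;
\item the levels of $T'$ of diameter at most $\delta$ have total area at least $(1-C\delta)|T|$;
\item $F'$ has zero entropy with respect to area on $T\setminus T'$;
\item $G'\ge(1-C\delta)G-C\log(1/\delta)/n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $U=F^n|_B$. Then $F^n=U^{-1}$ on $U(B)$.

\emph{Step 1: a slow cycle of slices.}
Take a very fine square grid, and let $k$ be the number of its cells that lie in the interior of $B$. The grid is so fine that the following hold.
\begin{itemize}
\item These cells fill a proportion $1-\delta$ of $B$, and their images under $F^j$, $0\le j<2n$, have diameter at most $\delta$.
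\item $DF$ varies by at most $\delta$ on each of these images.
\item On each cell, $\|DU\cdot A^{-1}-I\|\le\delta$, where $A$ is the value of $DU$ at its centre.
\item The Riemann sum $\sum|\text{cell}|\log\|A\|$ is at least $\int_B\log\|DU\|-\delta|B|$.
\end{itemize}
In the interior of each cell choose two disjoint closed rectangles that together fill a proportion $1-\delta$ of it. Take all $2k$ rectangles to be translates of $[0,w]\times[0,w']$. Number them $Q_0,\dots,Q_{2k-1}$ so that $Q_i$ and $Q_{2k-1-i}$ share a cell.

Choose $w_1>w$ with $2kw_1w'<|B|$, and let $\cA=(\R/2kw_1\Z)\times[0,w']$. Let $Q_i'$ be the rectangle of width $w$ centred in $[iw_1,(i+1)w_1]\times[0,w']$. There is an area-preserving embedding $\iota$ of a neighbourhood of $\cA$ into the interior of $B$ that maps each $Q_i'$ onto $Q_i$ by a translation. Indeed, start with any embedding that preserves area and orientation, and correct it by the following standard consequence of the disc theorem and Moser's theorem \cite{Mo} (cf.\ \cite{AK}). Two such embeddings of a finite disjoint union of closed rectangles into an open disc differ by a compactly supported area-preserving diffeomorphism.

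Let $P$ be a very large multiple of $k$. Cut $\cA$ into $2P$ equal vertical strips. Shrink each slightly about its centre, so that they become disjoint translates of a closed rectangle $R$. Let $e_t:R\to S_t$, $0\le t<2P$, be the resulting parametrizations of their images under $\iota$. We call the $S_t$ \emph{slices}.

Call $t$ \emph{good} if its strip lies in some $Q_i'$. Then $e_t$ is a translation. Moreover $t^*=2P-1-t$ is also good, and $S_{t^*}$ lies in the same cell as $S_t$. Let $A_t$ be the matrix of that cell. The good slices fill a proportion at least $1-2\delta$ of each cell.

Translate $\cA$ by the width of one strip, and cut this translation off as a twist in the neighbourhood of $\cA$. Through $\iota$ we obtain an area-preserving map $\rho$, supported in the interior of $B$, with $\rho e_t=e_{t+1}$ (indices modulo $2P$). It has zero entropy, and it tends to the identity in $C^1$ as $P\to\infty$.

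\emph{Step 2: the rotations.}
We define diffeomorphisms $\phi_t,\psi_t$ of $R$ for $t=0,\dots,P-1$ in turn. They are the identity if $t$ is not good. If $t$ is good, let $v$ be the push-forward of a constant unit vector field under $\psi_{t-1}\phi_{t-1}\cdots\psi_0\phi_0$. Lemma \ref{l:ctrl} for $(R,v,A_t)$ gives $\phi_t$. The same lemma for $(A_tR,(A_t\phi_t)_*v,A_t^{-1})$ gives a map $\tilde\psi_t$. Put $\psi_t=A_t^{-1}\tilde\psi_tA_t$.

All these maps preserve area, so the integrals in the lemma add up. For $\Psi=\psi_{P-1}\phi_{P-1}\cdots\psi_0\phi_0$ we obtain
\begin{equation}\label{e:grow}
\int_R\log\|D\Psi\|\ge2|R|\sum_{t<P\text{ good}}\Big((1-4\delta)\log\|A_t\|-C\log\frac1\delta\Big).
\end{equation}

\emph{Step 3: the new tower.}
For good $t<P$ put
\begin{align*}
\Theta&=e_t\phi_te_t^{-1}&&\text{on }S_t,\\
\Theta&=Ue_t\psi_te_t^{-1}U^{-1}&&\text{on }U(S_t),\\
\Theta&=Ue_{t^*}\psi_t^{-1}e_{t^*}^{-1}U^{-1}&&\text{on }U(S_{t^*}),\\
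\Xi&=e_{t^*}\phi_t^{-1}e_{t^*}^{-1}&&\text{on }S_{t^*}.
\end{align*}
Let $\Theta$ and $\Xi$ be the identity elsewhere, and set
\[
F'=\rho\,\Xi\,F\,\Theta,\qquad B'=S_0,\qquad n'=2nP .
\]
For $t<P$, the map $F'^{2n}$ read in the parametrizations $e_t$ equals $\psi_t\phi_t$ from $S_t$ to $S_{t+1}$. It equals $(\psi_t\phi_t)^{-1}$ from $S_{t^*}$ to $S_{t^*+1}$. So the last $P$ passages undo the first $P$, and $F'^{2n'}=\id$ on $S_0$. Thus $(F',B',n')$ is a tower, with levels $F^jS_t$.

Properties (1) and (3) are clear. Outside the slices, $F'^{2n}$ coincides with $\rho$ on $B$, which gives (4).

For (2), note that on $U(S_t)$ the derivative $D\Theta$ has the form
\[
(DU\cdot A_t^{-1})\,D\tilde\psi_t\,(DU\cdot A_t^{-1})^{-1},
\]
with the factors evaluated at suitable points. Each factor is within $\delta$ of $I$. The same holds on $U(S_{t^*})$, with $\tilde\psi_t^{-1}$, because $S_{t^*}$ lies in the same cell. So $D\Theta$, $D\Xi$ and $D\rho$ are within $C\delta$ of $I$. Since $\Theta$ moves points only within a cell or its image under $U$, (2) follows.

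Finally, $F'^{n'}=e_P\Psi e_0^{-1}$ on $S_0$, and $De_0$, $De_P$ are bounded independently of $P$. By the symmetry $t\mapsto t^*$ and the choice of the grid,
\[
2|R|\sum_{t<P\text{ good}}\log\|A_t\|\ge(1-2\delta)(nG-\delta)|B| .
\]
Divide \eqref{e:grow} by $n'|R|=2nP|R|\le n|B|$. For large $P$ this gives (5).
\end{proof}

\subsection{Proof of Theorem \ref{t:pesin}}
Let $\rho_0$ be a compactly supported twist that rotates almost all of the unit disc by $\pi$. Let $B_0$ fill almost all of the upper half of the rotated part. Let $\phi$ be a twist in a round disc inside $\rho_0B_0$, and put $F_0=\phi\rho_0\phi^{-1}$. Then $(F_0,B_0,1)$ is a tower, $F_0$ has zero entropy, and $|T_0|>(1-\eps/2)\pi$. Its growth is
\[
G_0=\frac1{|B_0|}\int_{\rho_0B_0}\log\|D\phi\|,
\]
which we can make as large as we like by choosing $\phi$.

Apply Proposition \ref{p:step} repeatedly with $\delta_k=2^{-k}\delta_0$, where $\delta_0$ is small in terms of $\eps$. We obtain towers $(F_k,B_k,n_k)$ with $n_k\ge2^k$. The series $\sum2^{-k}\log(1/\delta_k)$ converges. So if $G_0$ is large in terms of $\delta_0$, then (5) gives $G_k\ge1$ for all $k$.

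By (2), the $F_k$ converge in $C^1$ to a map $f$. This map has Jacobian $1$ and is the identity outside a compact subset of the open disc, so it is a diffeomorphism. By (3), the compact set $K=\bigcap T_k$ has area at least $(1-\eps)\pi$.

\emph{Entropy and ergodicity.}
By (1), $f$ cyclically permutes the levels of each $T_k$. The partitions of $K$ into levels are nested. By (3) and Borel--Cantelli, almost every point of $K$ lies in levels whose diameters tend to zero. So these partitions generate, and $(f,m)$ is isomorphic to an odometer. It is therefore ergodic with zero entropy. Outside $T_0$ we have $f=F_0$, and on $T_k\setminus T_{k+1}$ we have $f=F_{k+1}$. By (4), the entropy of $f$ with respect to area is zero.

\emph{Exponents.}
Fix $s\ge1$. The norms $\|DF_k\|_\infty$ are uniformly bounded. So subadditivity gives, for all $z$ and $n$,
\[
\log\|DF_k^n(z)\|\le\frac1s\sum_{j<n}\log\|DF_k^s(F_k^jz)\|+O(s).
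\]
Apply this with $n=n_k$ at $z\in B_k$ and at $F_k^{n_k}z$. The two left-hand sides are equal, because the two derivatives are inverse to each other. Adding and integrating over $B_k$, we find
\[
1\le G_k\le\frac1{s|T_k|}\int_{T_k}\log\|DF_k^s\|+O(s/n_k).
\]
Letting $k\to\infty$ gives $\frac1s\int\log\|Df^s\|\,dm\ge1$ for every $s$. By Kingman's theorem $\lambda_1\ge1$, and $\lambda_2=-\lambda_1$ because $f$ preserves area. \qed

\end{document}
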